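\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\newcommand{\R}{{\mathord{\mathbb R}}}
\newcommand{\Z}{{\mathord{\mathbb Z}}}
\newcommand{\N}{{\mathord{\mathbb N}}}
\newcommand{\C}{{\mathord{\mathbb C}}}
\newcommand{\E}{{\mathord{\mathbb E}}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\hh}{\mathfrak{h}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\wid}{wd}
\newcommand{\co}{\overline{\rm co}\,}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\begin{document}
\title{Zeros and analyticity of spin systems under the spectral condition}
\author{Claude}
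\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ classical spins on the unit sphere of $\R^n$, in zero external field, with a pair
interaction given by a complex symmetric matrix $J$. We assume only a bound on the operator norm of $J$.
We show that the partition function does not vanish if $\|J\| \leq n/2$, and that this constant is optimal.
Hence the high temperature expansion converges whenever $J$ is real and its spectrum lies in an interval of
length less than $n$. For the Ising model this gives a deterministic quasi-polynomial approximation scheme
up to the known hardness threshold. The same method shows that the ground state energy of $N$ two-level
atoms coupled to a massless field is analytic in the coupling constant, on a disc independent of $N$.
\end{abstract}

\section{Introduction}

A classical spin system with pair interaction is specified by its single spin measures and by a symmetric
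matrix $J$ of couplings. Its free energy stays analytic, as the number $N$ of spins grows, in any region which
is free of complex zeros of the partition function \cite{YL52}. In this paper we determine how close
these zeros can come to the origin when $J$ is measured in the operator norm.

Cluster expansions exclude zeros if the row sums $\sum_j |J_{ij}|$ are small, see for example \cite{I76}.
For the Ising model, precise zero-free regions in terms of row sums or of the maximal degree were found in
\cite{BB21,LSS19,PRS24}. Row sums can exceed the operator norm by a factor $\sqrt N$, so the ball
of matrices covered by such criteria shrinks to a point as $N \to \infty$. Beyond summable interactions,
analyticity is known for special $J$. Lattice dipole systems were treated by multiscale
renormalization \cite{GK83,BY90}, and typical mean field spin glasses by a second moment method \cite{BHLLR25}.

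For real $J$ much more is known. It was shown in \cite{BB19} that $O(n)$ models satisfy a logarithmic Sobolev
inequality, uniformly in $N$, under the {\it spectral condition} that the eigenvalues of $J$ lie in an interval
of length less than $n$. For the Ising model, $n=1$, this condition implies rapid mixing of the Glauber dynamics
\cite{EKZ22,AJKPV22}, and so the partition function can be approximated by a randomized algorithm in polynomial time.
For intervals of any fixed length greater than one the approximation problem is NP-hard \cite{GKK24}, as was
conjectured in \cite{K24}. These results do not locate the complex zeros. To our knowledge it has been open whether the
spectral condition implies a zero-free region independent of $N$, or analyticity of the free energy,
even if $n$ is replaced by an arbitrarily small constant. We also know of no deterministic approximation
scheme of quasi-polynomial complexity which covers all such matrices.

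The main result of this paper answers these questions in zero field, with the optimal constant.
The partition function has no zeros in the complex ball $\|J\| \leq n/2$, and every larger ball contains zeros if $N$ is large.
No lattice structure, decay, sign condition, or randomness is assumed. As corollaries we obtain a convergent
high temperature expansion and a deterministic algorithm on the whole range of the spectral condition.
We also give an application to matter coupled to radiation. For one atom, analyticity of the ground state energy in the
coupling constant was proven in \cite{GH09,HH11a,HH11b,A11}. These works do not provide a radius of convergence
which is uniform in the number of atoms. We obtain such a radius for two-level atoms with dipole coupling.

The strategy of the proof comes from the work of Hasler and Herbst on non-relativistic qed \cite{HH11c},
which builds on \cite{HH11a,HH11b}. They use rotation invariance to remove the terms which are linear in the field.
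Without these terms their renormalization transformation is a contraction for an interaction at the infrared
borderline, and analyticity, together with bounds on derivatives with respect to a parameter, can be carried through the iteration.
We follow this plan, with integration over one spin in place of the Feshbach map. By rotation invariance each spin is a
complex superposition of Gaussians {\it without linear term}. The variances of these Gaussians are our parameters.
Integrating out a spin turns out to be a contraction on analytic functions of the variances, and therefore it preserves
a bound on the logarithmic derivatives with respect to the remaining variances. If a linear term is present the
result is false, see Remark \ref{rem:field}.

Three further ideas are borrowed. Complex variances appear in the random walk representation of \cite{BFS82}.
Eliminating one variable at a time within a class of zero-free functions is familiar from proofs of the Lee--Yang
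theorem \cite{A70,LS81}. The optimal contraction estimate is deduced from a convolution theorem of Ruscheweyh
\cite{R77,R82}, which extends work of Ruscheweyh and Sheil-Small \cite{RS73} and of Suffridge \cite{S76}. The new observations are
that the Gaussian determinant satisfies the hypothesis of that theorem in each variance (Theorem \ref{thm:ini}),
that this property survives the elimination of a spin (Theorem \ref{thm:ren}), and that the single spin
measure satisfies the other hypothesis exactly up to the spectral threshold (Theorem \ref{thm:con1}).

\section{Model and Statement of Results}

For $x,y \in \C^d$ we write $x \cdot y = \sum_a x_a y_a$, without complex conjugation, and $|x|$ for the Euclidean norm.
By $\Sym_d$ we denote the complex symmetric $d \times d$ matrices, by $\| \cdot \|$ the operator norm, and by
$\| \cdot \|_1$ the trace norm. We set $D_r := \{ z \in \C : |z| < r \}$.

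Let $\nu_1,\ldots,\nu_N$ be probability measures on $\R^n$, and write $\sigma = (\sigma_1,\ldots,\sigma_N) \in \R^{nN}$.
For $J \in \Sym_{nN}$ the partition function is
\begin{equation} \label{eq:Z}
Z(J) := \int e^{\frac12 \sigma \cdot J \sigma} \prod_{i=1}^N d\nu_i(\sigma_i) .
\end{equation}
The interaction need not be isotropic in the spin components. If $Z(J) \neq 0$, the two point function is the matrix
$$
\Gamma(J) := Z(J)^{-1} \int \sigma \sigma^T e^{\frac12 \sigma \cdot J \sigma} \prod_{i=1}^N d\nu_i(\sigma_i) .
$$
Our assumption involves one spin at a time, and a number $r>0$.

\vspace{0.5cm}
\noindent
{\bf Hypothesis (H)} Each of the measures $\nu = \nu_i$ has the following properties:
\begin{itemize}
\item[(i)] $\nu$ is invariant under $O(n)$.
\item[(ii)] $M_\nu(z) := \int e^{\frac12 z |x|^2} d\nu(x)$ converges absolutely for $z \in D_r$.
\item[(iii)] For $z \in D_r$ we have $M_\nu(z) \neq 0$ and $\re \left( z M_\nu'(z)/M_\nu(z) \right) \geq - n/4$.
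\end{itemize}

\vspace{0.3cm}

By continuity, every invariant measure with a Gaussian tail satisfies (H) for some $r>0$. We speak of the
{\it $O(n)$ model} if each $\nu_i$ is the uniform distribution on the unit sphere. Then $M_\nu(z) = e^{z/2}$, and (H) holds
with $r = n/2$. The $O(1)$ model is the Ising model. Our main result is the following.

\begin{theorem} \label{thm:main}
Assume Hypothesis (H). Then for all $N \in \N$ and all $J \in \Sym_{nN}$ with $\|J\| < r$ the following holds.
\begin{itemize}
\item[(i)] $Z(J) \neq 0$. More precisely, $|Z(J)| \geq (1 + \|J\|/r)^{-nN/2}$.
\item[(ii)] The coefficients of the expansion $\log Z(zJ) = \sum_{m \geq 1} c_m(J) z^m$ satisfy
$$
|c_m(J)| \leq \frac{nN}{2m} \left( \frac{\|J\|}{r} \right)^m .
$$
\item[(iii)] $\| \Gamma(J) \| \leq (r - \|J\|)^{-1}$.
\end{itemize}
\end{theorem}

For the $O(n)$ model the radius obtained in this way cannot be improved.

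\begin{theorem} \label{thm:sharp}
In the $O(n)$ model, $Z(J) \neq 0$ for all $N$ and all $J \in \Sym_{nN}$ with $\|J\| \leq n/2$.
If $r > n/2$ and $N$ is sufficiently large, then $Z$ has a zero with $\|J\| < r$.
\end{theorem}

For real $J$ let $\wid(J)$ be the difference between the largest and the smallest eigenvalue.
The spectral condition reads $\wid(J) < n$.

\begin{corollary} \label{cor:free}
Consider the $O(n)$ model with real $J$. Then $Z(\beta J) \neq 0$ for all complex $\beta$ with $|\beta| \wid(J) \leq n$, and
\begin{equation} \label{eq:coef}
\frac{1}{N} |c_m(J)| \leq \frac{n}{2m} \left( \frac{\wid(J)}{n} \right)^m , \qquad m \geq 2 .
\end{equation}
If $J_N \in \Sym_{nN}$ are real, $\wid(J_N) \leq 1$, and $N^{-1} \log Z(\beta J_N)$ converges for $0 \leq \beta < n$,
then the limit extends analytically to $D_n$.
\end{corollary}

This applies to every translation invariant interaction on $\Z^d$ with bounded Fourier transform, in particular to the
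dipolar interaction. The interpolation method of Barvinok \cite{B16}, and its refinement for sparse matrices by
Patel and Regts \cite{PR17}, turn \eqref{eq:coef} into an algorithm.

\begin{corollary} \label{cor:alg}
Consider the Ising model with $N \geq 2$. Let $\delta, \epsilon \in (0,1)$ and
$m := \lceil \delta^{-1} \log (N/(\delta \epsilon)) \rceil$. There is a deterministic algorithm which, given a real $J$ with
$\wid(J) \leq 1 - \delta$, computes $\log Z(J)$ up to an error $\epsilon$ in $N^{O(m)}$ arithmetic operations.
If no row of $J$ has more than $\Delta \geq 2$ nonzero entries, then $N^{O(1)} \Delta^{O(m)}$ operations suffice,
which for fixed $\delta$ and $\Delta$ is polynomial in $N/\epsilon$.
\end{corollary}

At the price of a smaller constant, rotation invariance can be weakened to a single reflection. We call a measure
{\it even} if it is invariant under $x \mapsto -x$.

\begin{theorem} \label{thm:even}
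For $i=1,\ldots,N$ let $\nu_i$ be an even probability measure on the closed unit ball of $\R^{d_i}$, and let $d = \sum_i d_i$.
Then \eqref{eq:Z} satisfies $|Z(J)| \geq (2/3)^N$ for all $J \in \Sym_d$ with $\|J\| \leq 1/8$.
\end{theorem}

The constants do not depend on the dimensions $d_i$. This is what makes the method applicable to path integrals.
Let $\omega$ be a nonnegative injective self-adjoint operator in a separable Hilbert space $\hh$, and let
$v_1,\ldots,v_N \in D(\omega^{-1/2})$. We assume that there is a conjugation on $\hh$ which commutes with $\omega$ and fixes each $v_i$.
Let $U$ be a real symmetric $N \times N$ matrix. In the tensor product of $(\C^2)^{\otimes N}$ with the bosonic Fock space over $\hh$ we define
$$
H_g := \sum_{i} (1 - \sigma_i^x) + d\Gamma(\omega) + g \sum_{i} \sigma_i^z \left( a(v_i) + a^*(v_i) \right)
+ \frac{g^2}{2} \sum_{i,j} U_{ij} \sigma_i^z \sigma_j^z ,
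$$
where $\sigma_i^x, \sigma_i^z$ are Pauli matrices and $d\Gamma(\omega)$ is the free field energy. For real $g$ the interaction is
infinitesimally bounded with respect to $H_0$, so $H_g$ is self-adjoint and bounded below. We set
$$
G_{ij} := \langle \omega^{-1/2} v_i , \omega^{-1/2} v_j \rangle , \qquad \gamma := 2 \|G\| + \|U\| .
$$

\begin{theorem} \label{thm:atoms}
There is a universal constant $c>0$ such that for all $N$ and all real $g$ with $g^2 \gamma < c$ the infimum of the spectrum of $H_g$ is given
by a convergent series
$$
E(g) = \sum_{m=1}^\infty E^{(m)} g^{2m} , \qquad |E^{(m)}| \leq N (\gamma/c)^m .
$$
\end{theorem}

For photons, $\hh$ is the range of the transversal projection $P_\perp$ in $L^2(\R^3;\C^3)$, $\omega(k) = |k|$, and the conjugation is
$f(k) \mapsto \overline{f(-k)}$. Let the atoms have polarization densities $p_i \in C_c^\infty(\R^3;\R^3)$ with disjoint supports
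and $\|p_i\|_2 \leq 1$. Put $v_i = \omega^{1/2} P_\perp \widehat{p}_i$, and let
$U_{ij} = \langle \widehat{p}_i , (1 - P_\perp) \widehat{p}_j \rangle$ be the Coulomb energy. The entries of $G$ and $U$ decay in general only
like the inverse cube of the distance. But the $p_i$ are orthogonal, and so $\gamma \leq 3$ for any number and any arrangement of atoms.

We add two comments on the scope of these results. The randomized algorithms of \cite{EKZ22,AJKPV22} allow external fields,
whereas Corollary \ref{cor:alg} does not. Optimality in Theorem \ref{thm:sharp} refers to the class of all matrices. For particular
ensembles, such as the Sherrington--Kirkpatrick model, larger zero-free discs are known \cite{BHLLR25}.

\section{Outline of the Proof}

In Section \ref{sec:sym} we use the symmetry to write the Laplace transform of a spin as a series in a quadratic variable.
In Section \ref{sec:spaces} we read this series as a linear functional applied to a centered Gaussian, and we introduce the
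class of weights on which the iteration takes place. In Section \ref{sec:ini} we express the partition function as
the product of these functionals applied to a determinant, and we check that the determinant belongs to the class.
Section \ref{sec:ren} shows that the class is invariant under the elimination of a spin, provided the corresponding functional is
contractive. Contractivity is a statement about a single spin, and it is proven in Section \ref{sec:con}.
The results on classical spins are derived in Section \ref{sec:main}, and Theorem \ref{thm:atoms} in Section \ref{sec:atoms}.
The facts from function theory which we use are stated in Appendix A.

We write $(s)_k = s(s+1) \cdots (s+k-1)$ and $(2k-1)!! = (2k)!/(2^k k!)$. Both are equal to one for $k=0$.
The closed convex hull of a set $S \subset \C$ is denoted by $\co S$.

\section{Symmetries} \label{sec:sym}

For a measure $\nu$ which satisfies (i) and (ii) of Hypothesis (H) we define
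\begin{equation} \label{eq:bk}
b_k := \frac{\int |x|^{2k} d\nu(x)}{2^k (n/2)_k} , \qquad \text{so that} \qquad
M_\nu(z) = \sum_{k=0}^\infty b_k \frac{(n/2)_k}{k!} z^k .
\end{equation}
The $k$-th root of $(n/2)_k/k!$ tends to one. Hence $b(z) := \sum_k b_k z^k$ converges on $D_r$.

\begin{lemma} \label{lem:sym} \quad
\begin{itemize}
\item[(a)] If $\nu$ satisfies (i) and (ii) of Hypothesis (H), then for $\varphi \in \C^n$
$$
\int e^{\varphi \cdot x} d\nu(x) = \sum_{k=0}^\infty b_k \frac{(\varphi \cdot \varphi)^k}{2^k k!} .
$$
\item[(b)] If $\nu$ is an even complex measure of compact support in $\C^d$, then for $\varphi \in \C^d$
$$
\int e^{\varphi \cdot x} d\nu(x) = \sum_{k=0}^\infty \frac{1}{(2k-1)!!} \int \frac{(\varphi \cdot x x^T \varphi)^k}{2^k k!} d\nu(x) .
$$
\end{itemize}
\end{lemma}

\begin{proof}
In both cases the exponential series can be integrated term by term, and the odd terms vanish. This gives (b).
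In case (a), invariance under $O(n)$ implies
$$
\int (\varphi \cdot x)^{2k} d\nu(x) = \kappa_k \, (\varphi \cdot \varphi)^k \int |x|^{2k} d\nu(x)
$$
for real $\varphi$, and hence for complex $\varphi$, with $\kappa_k$ independent of $\nu$.
Inserting the standard Gaussian measure we find $\kappa_k = (2k-1)!!/(2^k (n/2)_k)$.
\end{proof}

\begin{remark} \label{rem:field} {\em
The symmetry cannot be dropped. Take Ising spins $\sigma_0,\ldots,\sigma_N$ with single spin weights proportional to
$e^{h \sigma_i}$, where $h \neq 0$ is real. Let $J_{0j} = J_{j0} = z/N$ for $j \geq 1$, and let all other entries be zero.
Then $\|J\| = |z| N^{-1/2}$, and as $N \to \infty$
$$
Z(J) = \frac{e^h \cosh^N (h + z/N) + e^{-h} \cosh^N (h - z/N)}{2 \cosh^{N+1} h} \to \frac{\cosh (h + z \tanh h)}{\cosh h}
$$
locally uniformly in $z$. The limit has zeros. By Hurwitz's theorem $Z$ has zeros of norm $O(N^{-1/2})$, however small $h$ is. }
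\end{remark}

\section{Spaces of Weights} \label{sec:spaces}

By a {\it ball of covariances} we mean one of the following two sets:
\begin{itemize}
\item the {\it scalar ball} $B = \{ \lambda 1_n : \lambda \in D_1 \} \subset \Sym_n$, which we identify with $D_1$,
\item the {\it matrix ball} $B = \{ \Lambda \in \Sym_d : \|\Lambda\|_1 < 1 \}$.
\end{itemize}
Let $\BB = B_1 \times \cdots \times B_N$ be a product of such balls. We identify $(\Lambda_1,\ldots,\Lambda_N) \in \BB$ with the
block diagonal matrix $\Lambda = \bigoplus_i \Lambda_i$. Note that $\|\Lambda\| < 1$.
Let $\OO(\BB)$ be the space of analytic functions on $\BB$. For $w \in \OO(\BB)$ we denote by $w_k$ the homogeneous part
of degree $k$ of its Taylor series, and we set
$$
(\EE_i w)(\Lambda) := \frac{d}{dz} w(\Lambda_1,\ldots,z \Lambda_i,\ldots,\Lambda_N) \Big|_{z=1} .
$$

\begin{definition}
For $s>0$ let $\WW_s(\BB)$ be the set of all $w \in \OO(\BB)$ which have no zeros and satisfy
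$$
\re \frac{\EE_i w}{w} \geq - \frac{s}{2} \quad \text{on } \BB , \qquad i = 1,\ldots,N .
$$
\end{definition}

A {\it functional} on a ball $B$ is a map $\ell : \OO(B) \to \C$ given by integration against a complex measure with compact
support in $B$. Functionals preserve analyticity in additional variables and commute with derivatives in these variables.

\begin{definition} Let $\ell$ be a functional on $B$.
\begin{itemize}
\item[(i)] We say that $\ell$ represents a complex measure $\mu$ if for all complex $\varphi$
$$
\ell \big( \Lambda \mapsto e^{\frac12 \varphi \cdot \Lambda \varphi} \big) = \int e^{\varphi \cdot x} d\mu(x) .
$$
\item[(ii)] We say that $\ell$ is $s$-contractive if for all $w \in \WW_s(B)$ and all $F \in \OO(B)$ with $\re F \geq 0$
$$
\ell(w) \neq 0 \qquad \text{and} \qquad \re \frac{\ell(wF)}{\ell(w)} \geq 0 .
$$
\end{itemize}
\end{definition}

A closed convex set is an intersection of half planes. Applying (ii) to the functions $e^{i\theta} F + {\rm const}$, we see that an
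$s$-contractive functional satisfies
\begin{equation} \label{eq:hull}
\frac{\ell(wF)}{\ell(w)} \in \co F(B) , \qquad w \in \WW_s(B) , \quad F \in \OO(B) .
\end{equation}
In particular, this complex average does not increase the supremum norm.

Lemma \ref{lem:sym} provides two families of functionals. If $\nu$ satisfies Hypothesis (H) and $0<t<r$, we define on the scalar ball
\begin{equation} \label{eq:ell1}
\ell_{\nu,t}(w) := \sum_{k=0}^\infty b_k t^k \frac{w^{(k)}(0)}{k!}
= \frac{1}{2\pi i} \oint_{|\lambda| = \rho} b(t/\lambda) w(\lambda) \frac{d\lambda}{\lambda} ,
\end{equation}
where $t/r < \rho < 1$. By Lemma \ref{lem:sym} (a) it represents the image of $\nu$ under $x \mapsto \sqrt{t} x$.
If $\nu$ is an even complex measure of compact support in $\C^d$, we define on the matrix ball
\begin{equation} \label{eq:ell2}
\ell_\nu(w) := \sum_{k=0}^\infty \frac{\int w_k(x x^T) d\nu(x)}{(2k-1)!!}
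= \frac{1}{2\pi i} \int \oint_{|\lambda| = \rho} \psi(1/\lambda) w(\lambda x x^T) \frac{d\lambda}{\lambda} d\nu(x) .
\end{equation}
Here $\psi(z) := \sum_k z^k/(2k-1)!!$ is entire, and $\rho>0$ is so small that
$\rho \|x x^T\|_1 = \rho |x|^2 \leq 1/2$ on the support of $\nu$. By Lemma \ref{lem:sym} (b), $\ell_\nu$ represents $\nu$.

\section{Initial Transformation} \label{sec:ini}

In this section we pass from the spins to their covariances. Let $B_i \subset \Sym_{d_i}$ be balls of covariances and
$d = \sum_i d_i$. For $C \in \Sym_d$ with $\|C\| < 1$ we define the zero-free function
\begin{equation} \label{eq:Phi}
\Phi_C(\Lambda) := \det(1 - \Lambda C)^{-1/2} := \exp \Big( \frac12 \sum_{m=1}^\infty \frac{\tr (\Lambda C)^m}{m} \Big) , \qquad \Lambda \in \BB .
\end{equation}

\begin{theorem} \label{thm:ini}
For $i=1,\ldots,N$ let $\ell_i$ be a functional on $B_i$ which represents a complex measure $\mu_i$ on $\C^{d_i}$
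with $\int e^{|x|^2/2} d|\mu_i| < \infty$. Put $L := \ell_1 \otimes \cdots \otimes \ell_N$ and
$\mu := \mu_1 \otimes \cdots \otimes \mu_N$. Then for $C \in \Sym_d$ with $\|C\| < 1$
\begin{equation} \label{eq:rep}
\int e^{\frac12 x \cdot C x} d\mu(x) = L(\Phi_C) .
\end{equation}
Moreover, $\Phi_C$ has the following properties.
\begin{itemize}
\item[(a)] If all $B_i$ are scalar balls in $\Sym_n$, then $\Phi_C \in \WW_{n/2}(\BB)$.
\item[(b)] If all $B_i$ are matrix balls and $\|C\| \leq 1/2$, then $\Phi_C \in \WW_1(\BB)$.
\end{itemize}
\end{theorem}

\begin{proof}
The homogeneous parts of $\Phi_C$ are
\begin{equation} \label{eq:wick}
(\Phi_C)_m(\Lambda) = \frac{1}{m!} \Big( \frac12 \partial_\varphi \cdot C \partial_\varphi \Big)^m
e^{\frac12 \varphi \cdot \Lambda \varphi} \Big|_{\varphi = 0} .
\end{equation}
Indeed, if $C$ is real and $\Lambda$ is real and positive definite, both sides equal the expectation of
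$(\frac12 x \cdot C x)^m/m!$ in the centered Gaussian measure with covariance $\Lambda$. Both sides are polynomials in $\Lambda$ and $C$,
so they agree everywhere. The exponential in \eqref{eq:wick} factorizes over the blocks, and thus $L$ maps it to
$\int e^{\varphi \cdot x} d\mu(x)$. It follows that
$$
L \big( (\Phi_C)_m \big) = \frac{1}{m!} \int \Big( \frac12 x \cdot C x \Big)^m d\mu(x) .
$$
We sum over $m$. On the left we use that $\sum_m (\Phi_C)_m$ converges uniformly on compact subsets of $\BB$, and on the right
we use dominated convergence. This proves \eqref{eq:rep}.

Let $P_i$ be the orthogonal projection onto the $i$-th block and $T := \Lambda C$. From \eqref{eq:Phi} we obtain
\begin{equation} \label{eq:logder}
\frac{\EE_i \Phi_C}{\Phi_C} = \frac12 \tr \left( P_i T (1-T)^{-1} \right) .
\end{equation}
For $y = (1-T)u$ we have
$$
\re \langle y , (1+T)(1-T)^{-1} y \rangle = |u|^2 - |Tu|^2 \geq 0 .
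$$
Since $2T(1-T)^{-1} = (1+T)(1-T)^{-1} - 1$, every diagonal entry of $T(1-T)^{-1}$ has real part at least $-1/2$.
In case (a) the trace in \eqref{eq:logder} is a sum of $n$ such entries, so the real part of \eqref{eq:logder} is at least $-n/4$.
In case (b) the modulus of \eqref{eq:logder} is at most $\frac12 \|\Lambda_i\|_1 \|C\| (1 - \|C\|)^{-1} \leq \frac12$.
\end{proof}

\section{Renormalization Transformation} \label{sec:ren}

We evaluate the right hand side of \eqref{eq:rep} one site at a time. Let $\BB' := B_2 \times \cdots \times B_N$.
For a weight $w$ and an observable $F$ in $\OO(\BB)$ we define
$$
(\RR w)(\Lambda') := \ell_1 \big( w(\cdot,\Lambda') \big) , \qquad \RR_w F := \frac{\RR(wF)}{\RR w} , \qquad \Lambda' \in \BB' .
$$
The next theorem shows that nothing is lost in such a step. This is the reason why our constants do not depend on $N$.

\begin{theorem} \label{thm:ren}
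Let $\ell_1,\ldots,\ell_N$ be $s$-contractive, $w \in \WW_s(\BB)$, and $F \in \OO(\BB)$.
\begin{itemize}
\item[(a)] If $N \geq 2$, then $\RR w \in \WW_s(\BB')$, and $\RR_w F$ is analytic with values in $\co F(\BB)$.
\item[(b)] $L(w) \neq 0$ and $L(wF)/L(w) \in \co F(\BB)$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) For fixed $\Lambda'$ the function $w(\cdot,\Lambda')$ belongs to $\WW_s(B_1)$. Hence the analytic function $\RR w$ has no zeros,
and by \eqref{eq:hull} the values of $\RR_w F$ lie in $\co F(\BB)$. For $i \geq 2$ the derivative $\EE_i$ commutes with $\RR$, so
$$
\frac{\EE_i \RR w}{\RR w} = \RR_w \Big( \frac{\EE_i w}{w} \Big) .
$$
The observable $\EE_i w/w$ is analytic and takes values in the half plane $\re z \geq -s/2$. By what we have just shown,
so does its image under $\RR_w$. Thus $\RR w \in \WW_s(\BB')$.

(b) For $N=1$ this is the definition together with \eqref{eq:hull}. For $N \geq 2$ let $L' := \ell_2 \otimes \cdots \otimes \ell_N$.
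Then $L(w) = L'(\RR w)$ and $L(wF) = L'( \RR w \cdot \RR_w F)$, and the claim follows from (a) by induction.
\end{proof}

\section{Contraction Estimates} \label{sec:con}

It remains to show that the functionals \eqref{eq:ell1} and \eqref{eq:ell2} are contractive.

\begin{theorem} \label{thm:con1}
If $\nu$ satisfies Hypothesis (H) and $0<t<r$, then $\ell_{\nu,t}$ is $n/2$-contractive.
\end{theorem}

\begin{proof}
We apply Theorem \ref{thm:rusch} of Appendix A with $\alpha := 1 - n/4$, so that $2 - 2\alpha = n/2$. Let $f(z) := z \, b(rz)$.
This function is analytic on $D_1$, and $f'(0) = b_0 = 1$. By \eqref{eq:bk} its Hadamard product with $z(1-z)^{-n/2}$ is
$$
\sum_{k=0}^\infty b_k r^k \frac{(n/2)_k}{k!} z^{k+1} = z M_\nu(rz) .
$$
By (iii) of Hypothesis (H), this function is starlike of order $\alpha$. Here the inequality in (iii) is strict by the minimum principle,
since its left hand side is harmonic and vanishes at the origin. Thus $f$ is prestarlike of order $\alpha$.

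Let $w \in \WW_{n/2}(D_1)$. For the same reason $u(z) := z w(z)/w(0)$ is starlike of order $\alpha$.
With $\theta := t/r$ we have for every $F \in \OO(D_1)$
$$
\big( f * (uF) \big)(\theta) = \frac{\theta}{w(0)} \, \ell_{\nu,t}(wF) .
$$
Theorem \ref{thm:rusch} now states that $\ell_{\nu,t}(w) \neq 0$ and $\ell_{\nu,t}(wF)/\ell_{\nu,t}(w) \in \co F(D_1)$.
\end{proof}

The estimate on the matrix ball is elementary. Its proof is modeled on that of Bohr's inequality for power series.
For a complex measure $\nu$ of compact support in $\C^d$ let $a_k(\nu)$ be the supremum of $|\int Q \, d\nu|$ over all
homogeneous polynomials $Q$ of degree $2k$ which are bounded by one on the unit ball of $\C^d$.

\begin{theorem} \label{thm:con2}
Let $\nu$ be an even complex measure of compact support in $\C^d$ with
\begin{equation} \label{eq:small}
\nu(\C^d) = 1 , \qquad \sum_{k=1}^\infty \frac{2k+1}{(2k-1)!!} \, a_k(\nu) \leq 1 .
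\end{equation}
Then $\ell_\nu$ is $1$-contractive, and $|\ell_\nu(w)/w(0) - 1| \leq 1/3$ for all $w \in \WW_1(B)$.
\end{theorem}

\begin{proof}
Let $w \in \WW_1(B)$ and $F \in \OO(B)$ with $\re F \geq 0$. Dividing $w$ by a constant and subtracting an imaginary constant
from $F$, we may assume that $w(0) = 1$ and $F(0) \geq 0$. Fix $x \in \C^d$ with $|x| \leq 1$ and put $\Lambda = x x^T$.
Then $z \Lambda \in B$ for $z \in D_1$, and the function
$$
\frac{z \, \partial_z w(z\Lambda)}{w(z\Lambda)} = \sum_{j \geq 1} q_j z^j
$$
has real part at least $-1/2$. Lemma \ref{lem:cara} gives $|q_j| \leq 1$. Comparing coefficients we find
$k w_k(\Lambda) = \sum_{j=1}^k q_j w_{k-j}(\Lambda)$, and so $|w_k(\Lambda)| \leq 1$ by induction.
Lemma \ref{lem:cara} also gives $|F_j(\Lambda)| \leq 2F(0)$ for $j \geq 1$. Therefore
$$
\big| \big( w (F - F(0)) \big)_k(\Lambda) \big| = \Big| \sum_{j=1}^k F_j(\Lambda) w_{k-j}(\Lambda) \Big| \leq 2k F(0) .
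$$
These are bounds on homogeneous polynomials of degree $2k$ in $x$. With $\alpha_k := a_k(\nu)/(2k-1)!!$ we conclude from \eqref{eq:ell2} that
$$
|\ell_\nu(w) - 1| \leq \sum_{k \geq 1} \alpha_k , \qquad
|\ell_\nu(wF) - F(0) \ell_\nu(w)| \leq F(0) \sum_{k \geq 1} 2k \alpha_k .
$$
By \eqref{eq:small} we have $\sum_k \alpha_k \leq 1/3$ and $\sum_k 2k \alpha_k \leq 1 - \sum_k \alpha_k \leq |\ell_\nu(w)|$.
Hence $\ell_\nu(wF)/\ell_\nu(w)$ lies within distance $F(0)$ of $F(0)$, and its real part is nonnegative.
\end{proof}

\begin{corollary} \label{cor:con2}
Let $\mu_i$ be even complex measures of compact support in $\C^{d_i}$ which satisfy \eqref{eq:small}. Then for
$C \in \Sym_d$ with $\|C\| \leq 1/2$
$$
\Big| \int e^{\frac12 x \cdot C x} \prod_{i=1}^N d\mu_i(x_i) \Big| \geq (2/3)^N .
$$
\end{corollary}

\begin{proof}
By Theorem \ref{thm:ini} the integral is obtained from $\Phi_C \in \WW_1(\BB)$ by $N$ renormalization steps. By Theorems \ref{thm:con2}
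and \ref{thm:ren} (a), all intermediate weights are of class $\WW_1$. We have $\Phi_C(0) = 1$, and by Theorem \ref{thm:con2} each step multiplies
the value at the origin by a number of modulus at least $2/3$.
\end{proof}

\section{Main Theorem} \label{sec:main}

\noindent
{\it Proof of Theorem \ref{thm:main}.}
Choose $t$ with $\|J\| < t < r$, and put $C := J/t$ and $\ell_i := \ell_{\nu_i,t}$. We apply Theorem \ref{thm:ini} to the distributions
of the vectors $\sqrt{t} \sigma_i$. They satisfy its integrability condition by (ii) of Hypothesis (H). We obtain
\begin{equation} \label{eq:ZL}
Z(J) = L(\Phi_{J/t}) , \qquad \Phi_{J/t} \in \WW_{n/2}(\BB) .
\end{equation}
Theorems \ref{thm:con1} and \ref{thm:ren} (b) show that $Z(J) \neq 0$.

Since $\Phi_{zC}(\Lambda) = \Phi_C(z\Lambda)$, differentiation of \eqref{eq:ZL} gives
$$
\frac{\partial_z Z(zJ)|_{z=1}}{Z(J)} = \frac{L(\Phi_C F)}{L(\Phi_C)} , \qquad F := \sum_{i=1}^N \frac{\EE_i \Phi_C}{\Phi_C} .
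$$
We have $\re F \geq -nN/4$. By Theorem \ref{thm:ren} (b) the same bound holds for the left hand side, for every $J$ with $\|J\| < r$.
Let $J \neq 0$ and set $u(z) := Z(z r J/\|J\|)$ for $z \in D_1$. Then
$$
p(z) := 1 + \frac{4}{nN} \frac{z u'(z)}{u(z)} = 1 + \frac{4}{nN} \sum_{m \geq 1} m \, c_m(J) \Big( \frac{r z}{\|J\|} \Big)^m
$$
has nonnegative real part on $D_1$. The coefficient bound of Lemma \ref{lem:cara} yields (ii). The lower bound of that lemma yields
$$
\frac{d}{dy} \log |u(y)| \geq - \frac{nN}{2(1+y)} , \qquad 0 < y < 1 .
$$
Integrating from $0$ to $\|J\|/r$ we obtain (i).

To show (iii), let $x,y \in \C^{nN}$ be unit vectors and $A := x y^T + y x^T$, so that $\|A\|_1 \leq 2$.
Differentiating \eqref{eq:ZL} in the direction $A$ we find
$$
x \cdot \Gamma(J) y = \frac{L(\Phi_C F_A)}{L(\Phi_C)} , \qquad F_A(\Lambda) := \frac{1}{2t} \tr \left( (1 - \Lambda C)^{-1} \Lambda A \right) .
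$$
On $\BB$ we have $|F_A| \leq (t - \|J\|)^{-1}$. We apply Theorem \ref{thm:ren} (b) and let $t \uparrow r$.
\qed

\vspace{0.5cm}

\noindent
{\it Proof of Theorem \ref{thm:sharp}.}
In the $O(n)$ model $Z$ is entire. By Theorem \ref{thm:main} (i) with $r = n/2$ and continuity,
$|Z(J)| \geq 2^{-nN/2}$ on the closed ball $\|J\| \leq n/2$.

For the converse we use the Curie--Weiss model. Let $P$ be the orthogonal projection in $\R^{nN}$ onto the configurations with
$\sigma_1 = \cdots = \sigma_N$. The matrix $J = \beta (P - \frac12)$ has norm $|\beta|/2$, and
$$
Z(J) = e^{-\beta N/4} Y_N(\beta) , \qquad Y_N(\beta) := \E \, e^{\beta |S|^2/(2N)} , \qquad S := \sum_{i} \sigma_i ,
$$
where $\E$ refers to the product of the uniform measures. Let $r > n/2$, and suppose that $Y_N$ has no zero in $D_{2r}$ for infinitely many $N$.
For these $N$ the functions $f_N := N^{-1} \log Y_N$ are analytic on $D_{2r}$, with $f_N(0) = 0$ and $\re f_N \leq r$.
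By Lemma \ref{lem:cara} they are locally bounded, so a subsequence converges to an analytic function $f$.
For $\beta < 0$, Jensen's inequality and $\E |S|^2 = N$ give $e^{\beta/2} \leq Y_N(\beta) \leq 1$. Hence $f$ vanishes identically.

Now let $n < \beta < 2r$. Tilt the distribution of each spin by the factor $e^{h \, e \cdot \sigma_i}$, with $e$ a unit vector and $h>0$ small.
The tilted distribution has mean $(h/n + O(h^3)) e$ and relative entropy $h^2/(2n) + O(h^4)$. Jensen's inequality with respect
to the tilted product measure gives
$$
f_N(\beta) \geq \frac{\beta h^2}{2n^2} - \frac{h^2}{2n} + O(h^4) ,
$$
with an error term independent of $N$. The right hand side is positive for small $h$, which contradicts $f = 0$.
\qed

\vspace{0.5cm}

\noindent
{\it Proof of Corollary \ref{cor:free}.}
Let $a$ be the mean of the largest and the smallest eigenvalue of $J$. Then $\|J - a\| = \wid(J)/2$. Since $|\sigma|^2 = N$, we have
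$Z(\beta J) = e^{\beta a N/2} Z(\beta (J - a))$. Thus the absence of zeros follows from Theorem \ref{thm:sharp}.
Moreover $c_m(J) = c_m(J-a)$ for $m \geq 2$. As $c_m$ is homogeneous of degree $m$, the bound of Theorem \ref{thm:main} (ii) holds for
matrices of any norm, and this gives \eqref{eq:coef}. In the last statement, \eqref{eq:coef} and convergence at one point $\beta>0$
imply that $c_1(J_N)/N$ is bounded. So the free energies are locally bounded on $D_n$, and Vitali's theorem applies.
\qed

\vspace{0.5cm}

\noindent
{\it Proof of Corollary \ref{cor:alg}.}
The algorithm returns $\sum_{k \leq m} c_k(J)$. By \eqref{eq:coef} the error is at most $N (1-\delta)^m/\delta \leq \epsilon$.
The moment $\E (\sigma \cdot J \sigma)^k$ is a sum of $N^{2k}$ terms, and the expectation of a product of spins is one if every index occurs an even number of
times and zero otherwise. The coefficients $c_1,\ldots,c_m$ are obtained from the first $m$ moments by taking the logarithm
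of a power series, in $O(m^2)$ operations. This proves the first claim.

For $A \subset \{1,\ldots,N\}$ let $J_A$ be the restriction of $J$ to $A$. Then
$$
\widehat{c}_k(A) := \sum_{A' \subset A} (-1)^{|A \setminus A'|} c_k(J_{A'})
$$
is the sum of those monomials of $c_k(J)$ whose set of indices is exactly $A$. Hence $c_k(J) = \sum_A \widehat{c}_k(A)$, and
$\widehat{c}_k(A) = 0$ if $|A| > 2k$. Since $\log Z$ is additive over the components of the graph of $J$, we also have
$\widehat{c}_k(A) = 0$ unless $A$ is connected. The connected sets of size at most $2m$ can be listed in $N^{O(1)} \Delta^{O(m)}$ steps,
because each of them is the range of a walk of length at most $4m$. For each such set, $\widehat{c}_k(A)$ is computed by summing over all
spin configurations, in $2^{O(m)}$ operations.
\qed

\vspace{0.5cm}

\noindent
{\it Proof of Theorem \ref{thm:even}.}
Let $\mu_i$ be the distribution of $\sigma_i/2$ and $C := 4J$. Then $a_k(\mu_i) \leq 4^{-k}$, and the sum in \eqref{eq:small} is at most
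$\frac34 + \frac53 \sum_{k \geq 2} 4^{-k} = \frac89$. The claim follows from Corollary \ref{cor:con2}.
\qed

\section{Atoms Coupled to a Massless Field} \label{sec:atoms}

In this section we prove Theorem \ref{thm:atoms}. We cut the path of each atom into pieces of length two and treat each piece as one even spin.
We may assume $\gamma > 0$.

\vspace{0.5cm}

\noindent
\underline{Step 1:} Path integral.

\vspace{0.3cm}

We diagonalize the $\sigma_i^z$ and use the Schr\"odinger representation of Fock space determined by the conjugation.
The Hilbert space becomes $L^2$ of a probability measure, the normalized ground state $\Psi$ of $H_0$ becomes the constant function one, and
the interaction becomes a multiplication operator. The semigroup $e^{-TH_0}$ is that of a Gaussian field and of $N$
independent stationary processes $Y_i(t) \in \{-1,1\}$ which jump at rate one, so that $\E \, Y_i(0) Y_i(t) = e^{-2|t|}$.
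The Feynman--Kac formula, followed by the Gaussian integration over the field, gives
\begin{equation} \label{eq:fk}
\langle \Psi , e^{-TH_g} \Psi \rangle = Z_T(g^2) , \qquad Z_T(z) := \E \, e^{\frac{z}{2} \langle Y , K Y \rangle} .
\end{equation}
This standard computation is the same for every $N$, see \cite{S89,A11} for $N=1$. Here $K$ is the real symmetric operator on $L^2([0,T];\C^N)$ given by
$$
(Kf)_i(t) = \sum_j \int_0^T \langle v_i , e^{-|t-t'| \omega} v_j \rangle f_j(t') dt' - \sum_j U_{ij} f_j(t) .
$$
The Fourier transform of the integral kernel is the matrix $\langle v_i , 2\omega (\omega^2 + \xi^2)^{-1} v_j \rangle$, which lies between
$0$ and $2G$. Hence $\|K\| \leq \gamma$. The semigroup $e^{-TH_g}$ preserves positivity and $\Psi = 1$. This implies \cite[Section 2]{AH12}
\begin{equation} \label{eq:lim}
E(g) = - \lim_{T \to \infty} T^{-1} \log Z_T(g^2) , \qquad g \in \R .
\end{equation}

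\vspace{0.3cm}

\noindent
\underline{Step 2:} The single site measure.

\vspace{0.3cm}

We fix the constants
$$
\kappa := \sum_{k \geq 1} \frac{(2k+1) 3^k}{(2k-1)!!} , \qquad \tau := \frac{1}{24 \kappa} , \qquad \eta := \frac{\tau}{\sqrt2} , \qquad c := \frac{\eta^2}{2} .
$$
For $p \in \N$ let $\Pi_p$ be the orthogonal projection onto functions which are constant on the intervals $[2j/p, 2(j+1)/p)$.
On $[0,2]$ we identify its range with $\C^p$, using the normalized indicator functions as a basis. Let $X$ be a copy of the jump process on $[0,2]$, and let
$\zeta^-, \zeta^+$ be uniformly distributed on the unit circle, all three being independent. We define a complex measure $\mu$ on $\C^{p+2}$ by
$$
\int Q \, d\mu := \E \left[ Q(\eta \Pi_p X , \zeta^- , \zeta^+)
\big( 1 + \sqrt2 X(0) \overline{\zeta^-} \big) \big( 1 + \sqrt2 X(2) \overline{\zeta^+} \big) \right] .
$$
It has compact support and total mass one. It is even, since the distribution of $(X,\zeta^-,\zeta^+)$ and the two weight factors are invariant under a simultaneous
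change of sign.

We verify \eqref{eq:small}. Let $Q$ be homogeneous of degree $2k \geq 2$ with $|Q(x)| \leq |x|^{2k}$.
The vector $y = \eta \Pi_p X$ satisfies $|y| \leq \tau$. So $z \mapsto Q(zy/\tau, \zeta^-,\zeta^+)$ is bounded by $3^k$ on $D_1$, and the Schwarz lemma gives
$$
|Q(y,\zeta^-,\zeta^+) - Q(0,\zeta^-,\zeta^+)| \leq 2 \tau 3^k .
$$
The product of the two weight factors has modulus at most $6$. If $Q(y,\zeta^-,\zeta^+)$ is replaced by $Q(0,\zeta^-,\zeta^+)$, then only the
monomial $\zeta^- \zeta^+$ survives the integration over the circles. It occurs only for $k=1$, its coefficient has modulus at most $2$, and it
is multiplied by $2 \, \E \, X(0) X(2) = 2 e^{-4}$. Therefore
$$
a_k(\mu) \leq 4 e^{-4} \delta_{k,1} + 12 \tau 3^k .
$$
The sum in \eqref{eq:small} is thus at most $12 e^{-4} + 12 \tau \kappa < 1$, for every $p$.

\vspace{0.5cm}

\noindent
\underline{Step 3:} If $T = 2q$ with $q \in \N$, and $|z| \gamma \leq c$, then $|Z_T(z)| \geq (2/3)^{Nq}$.

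\vspace{0.3cm}

We take one copy of $\mu$ for each pair $(i,j)$ with $1 \leq i \leq N$ and $1 \leq j \leq q$. Let $\widetilde{Y}_i$ be the path on $[0,T]$
obtained by concatenating $X_{i,1},\ldots,X_{i,q}$. We define a block diagonal symmetric matrix $C$. On the path variables it is
$z \eta^{-2} \Pi_p K \Pi_p$. On the circle variables its only nonzero entries are equal to $1/2$, and they connect $\zeta^+_{i,j}$ with $\zeta^-_{i,j+1}$.
Then $\|C\| \leq 1/2$, and
$$
\frac12 x \cdot C x = \frac{z}{2} \langle \Pi_p \widetilde{Y} , K \Pi_p \widetilde{Y} \rangle
+ \frac12 \sum_{i} \sum_{j<q} \zeta^+_{i,j} \zeta^-_{i,j+1} .
$$
We integrate over the circles first. For independent uniform $\zeta,\zeta'$ and numbers $y,y'$ we have
$$
\E \left[ (1 + \sqrt2 y \overline{\zeta}) (1 + \sqrt2 y' \overline{\zeta'}) e^{\zeta \zeta'/2} \right] = 1 + y y' ,
$$
and the unpaired variables $\zeta^-_{i,1}$, $\zeta^+_{i,q}$ contribute a factor one. This leaves the weight
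$\prod_i \prod_{j<q} (1 + X_{i,j}(2) X_{i,j+1}(0))$. Each factor is two if the adjacent pieces match, and zero otherwise.
By the Markov property, $\widetilde{Y}$ has under this weight the distribution of $Y$. Corollary \ref{cor:con2} now gives
$$
\big| \E \, e^{\frac{z}{2} \langle \Pi_p Y , K \Pi_p Y \rangle} \big| \geq (2/3)^{Nq} .
$$
As $p \to \infty$ we have $\Pi_p Y \to Y$ in $L^2$, and the exponent is bounded by $cNT/2$. Step 3 follows by dominated convergence.

\vspace{0.5cm}

\noindent
\underline{Step 4:} The limit $T \to \infty$.

\vspace{0.3cm}

By Step 3, $E_q(z) := -(2q)^{-1} \log Z_{2q}(z)$ is analytic on $D_{c/\gamma}$, with $E_q(0) = 0$ and $\re E_q \leq N/2$.
Lemma \ref{lem:cara}, applied to $N/2 - E_q$, bounds its $m$-th Taylor coefficient by $N (\gamma/c)^m$.
In particular the sequence $(E_q)$ is locally bounded. By \eqref{eq:lim} it converges on $[0,c/\gamma)$.
By Vitali's theorem it converges on $D_{c/\gamma}$ to an analytic function, which obeys the same coefficient bounds and
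takes the value $E(g)$ at $z = g^2$. This proves Theorem \ref{thm:atoms}.
\qed

\section*{Appendix A: Results from Function Theory}

The first lemma collects the classical inequalities of Carath\'eodory and Harnack. Both follow at once from the Herglotz representation.

\begin{lemma} \label{lem:cara}
Let $p(z) = \sum_{k \geq 0} p_k z^k$ be analytic on $D_1$ with $\re p \geq 0$. Then
$$
|p_k| \leq 2 \re p_0 \quad (k \geq 1) , \qquad \re p(z) \geq \frac{1 - |z|}{1 + |z|} \re p_0 .
$$
\end{lemma}

The Hadamard product of $f(z) = \sum_k f_k z^k$ and $u(z) = \sum_k u_k z^k$ is $(f*u)(z) := \sum_k f_k u_k z^k$.
Let $\alpha < 1$. A function $u \in \OO(D_1)$ with $u(0) = 0$ and $u'(0) = 1$ is {\it starlike of order} $\alpha$ if it has no other zero and
$$
\re \frac{z u'(z)}{u(z)} > \alpha , \qquad z \in D_1 .
$$
A function $f \in \OO(D_1)$ with $f(0) = 0$ and $f'(0)=1$ is {\it prestarlike of order} $\alpha$ if its Hadamard product with
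$z (1-z)^{-(2 - 2\alpha)}$ is starlike of order $\alpha$. The following theorem is due to Ruscheweyh \cite{R77}, see
\cite[Chapter 2, in particular Theorem 2.4]{R82}.

\begin{theorem} \label{thm:rusch}
Let $\alpha < 1$, let $f$ be prestarlike of order $\alpha$, and let $u$ be starlike of order $\alpha$.
Then $f*u$ is starlike of order $\alpha$. In particular $(f*u)(z) \neq 0$ for $0 < |z| < 1$. Moreover, for every $F \in \OO(D_1)$,
$$
\frac{(f * (uF))(z)}{(f*u)(z)} \in \co F(D_1) , \qquad 0 < |z| < 1 .
$$
\end{theorem}

\end{document}
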